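# Sets avoiding unit distance have density exponentially smaller than 2⁻ᵈ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m_1(\mathbb R^d)$ be the supremum of the upper densities of measurable subsets of $\mathbb R^d$ with no two points at distance 1. We prove that $m_1(\mathbb R^d)\le(2+\varepsilon_0)^{-d}$ for an absolute constant $\varepsilon_0>0$ and all large $d$. This settles the conjecture $m_1(\mathbb R^d)<2^{-d}$ in all sufficiently high dimensions. Together with a transfer theorem of Davies, it gives $\chi(\mathbb R^d)\ge(2+\varepsilon_0)^d$, an exponential improvement on the best known lower bound for the chromatic number of Euclidean space.

## 1. Introduction

Call a set $A\subseteq\mathbb R^d$ *avoiding* if it is measurable and has no two points at distance 1. Put
$$m_1(\mathbb R^d)=\sup_{A\text{ avoiding}}\ \limsup_{R\to\infty}\frac{\operatorname{vol}(A\cap[-R,R]^d)}{(2R)^d}.$$
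Let $\chi(\mathbb R^d)$ be the chromatic number of the unit-distance graph, and let $\chi_m(\mathbb R^d)$ be its version with measurable colour classes. Then $\chi_m(\mathbb R^d)\ge1/m_1(\mathbb R^d)$.

### Previous results

Erdős conjectured that $m_1(\mathbb R^2)<1/4$. This was proved by Ambrus, Csiszárik, Matolcsi, Varga and Zsámboki [1]. The general conjecture
$$m_1(\mathbb R^d)<2^{-d}\qquad(d\ge2)$$
is also attributed to Erdős; see [3]. Its non-strict form would have followed from a conjecture of Moser recorded by Larman and Rogers [11], but that conjecture is false [13]. Keleti, Matolcsi, Oliveira and Ruzsa [9] proved that the density is less than $2^{-d}$ for sets with *block structure*, meaning that "distance less than 1" is an equivalence relation on the set.

In high dimensions, Frankl and Wilson [7] showed that $\chi(\mathbb R^d)$ grows exponentially. Raigorodskii [14] obtained $\chi(\mathbb R^d)\ge(1.239\ldots+o(1))^d$, and Bachoc, Passuello and Thiery [2] obtained $m_1(\mathbb R^d)\le(1.268\ldots+o(1))^{-d}$. The best known bounds date from 2026:
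$$(2+o(1))^d\le \frac1{m_1(\mathbb R^d)}\le\chi(\mathbb R^d)\le\Big(\frac{3\sqrt3}{2}+o(1)\Big)^d .$$
The first two inequalities are due to Davies [4]; see also [10]. The last is due to Hoffman [8], with a simple proof by Davies [5].

These bounds do not give $m_1(\mathbb R^d)\le 2^{-d}$ in any dimension, and the numerical bounds in [4] for $4\le d\le24$ all exceed $2^{-d}$. Davies [4] conjectured that one of the two bases, $2$ or $3\sqrt3/2$, is tight, without specifying which.

### New results

**Theorem 1.** There are absolute constants $\varepsilon_0>0$ and $d_0$ such that, for all $d\ge d_0$,
$$m_1(\mathbb R^d)\le(2+\varepsilon_0)^{-d}.$$
In particular, $m_1(\mathbb R^d)<2^{-d}$ and $\chi_m(\mathbb R^d)\ge(2+\varepsilon_0)^d$ for $d\ge d_0$.

Theorem 1.1 of the preprint [4] states that $\chi(\mathbb Q^d)=\chi(\mathbb R^d)=\chi_m(\mathbb R^d)$ for $d\ge5$. We use it only to deduce the following.

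**Corollary 2.** For all large $d$, $\ \chi(\mathbb R^d)=\chi(\mathbb Q^d)\ge(2+\varepsilon_0)^d$.

Thus the base 2 is not tight. Our $\varepsilon_0$ is effective but very small. We do not determine the true base, and we do not settle the conjecture for $3\le d<d_0$.

### The idea

Dumitrescu and Jiang [6, Theorem 3] showed that the chromatic number of an intersection graph of unit balls can exceed its clique number by an exponential factor. Their argument combines two volume estimates. By the isodiametric inequality, a clique is no larger than a ball. Balls, however, pack space with exponentially small density.

We apply the same combination to avoiding sets. Density $2^{-d}$ corresponds to clusters that are balls of diameter 1 whose doubles tile space, so an exponential packing loss should occur. The difficulty is that a general avoiding set has no clusters, since "distance less than 1" need not be transitive. The proof has four steps.

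1. We prove an averaged isodiametric inequality for all avoiding sets (Section 3).
2. If the density is near $2^{-d}$, this inequality is nearly tight (Section 4).
3. Near-tightness forces the set to contain large portions of balls of radius about $1/2$ (Section 5).
4. Suitable cores of these portions, dilated by a factor $2.1$, still overlap very little (Section 6). This contradicts the assumed density.

The spectral representation in Section 3 is standard; see Oliveira and Vallentin [12]. A special case of Sections 3 and 4 reproves Davies's bound $(2+o(1))^{-d}$. I claim no novelty for that special case, whose ingredients may overlap with his. The proof of Theorem 1 uses only textbook results.

## 2. Conventions

Until the last paragraph of the proof, $d$ is odd, and
$$d=2m+3,\qquad n=d-1=2m+2.$$
"Large $d$" means that $d$ exceeds a threshold depending only on the fixed parameters, never on the sets involved.

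Let $B(x,r)$ denote a closed ball, let $\omega_d=\operatorname{vol}B(0,1)$, and let $\Delta=2^{-d}\omega_d$ be the volume of a ball of diameter 1. By Stirling's formula, for large $d$,
$$d^{-1}(2\pi e/d)^{d/2}\le\omega_d\le(2\pi e/d)^{d/2}.\tag{1}$$

A set $A$ is *$\varepsilon$-dense* if, for some $L\ge d$,
$$A\subseteq[0,L]^d\quad\text{and}\quad \operatorname{vol}A\ge2^{-d}e^{-\varepsilon d}L^d.$$
We shall find $\varepsilon>0$ such that no avoiding set is $\varepsilon$-dense for large odd $d$.

For a bounded set $A$ of positive measure and an interval $I$, define
$$D_A(I)=\frac{\operatorname{vol}_{2d}\{(u,v)\in A^2:|u-v|\in I\}}{\operatorname{vol}A}.$$
This is the average, over $u\in A$, of the volume of the part of $A$ whose distance from $u$ lies in $I$.

For points $p_1,\dots,p_k$ with centroid $\bar p$, and any point $x$,
$$\sum_{i<j}|p_i-p_j|^2=k\sum_i|p_i-\bar p|^2\le k\sum_i|p_i-x|^2.\tag{2}$$
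Taking $k=11$ gives a case of Rankin's packing bound:

**(R)** Among any 11 points in a ball of radius $\rho$, two are at distance at most $\sqrt{2.2}\,\rho$.

## 3. An isodiametric inequality for avoiding sets

Let $A\subseteq[0,L]^d$ be a **compact** avoiding set of positive measure. Let $F(r)\ge0$ be the average of $\operatorname{vol}(A\cap(A+x))/\operatorname{vol}A$ over the sphere $|x|=r$. Then
$$D_A(I)=d\,\omega_d\int_I F(r)r^{d-1}\,dr.\tag{3}$$

Regard $A$ as a subset of the torus $\mathbb R^d/(L+3)\mathbb Z^d$. By Parseval's identity, for $|x|\le2$,
$$\frac{\operatorname{vol}(A\cap(A+x))}{\operatorname{vol}A}=\sum_\xi p_\xi e^{i\xi\cdot x},$$
where $p_\xi\ge0$, $\sum_\xi p_\xi=1$ and $p_0=\operatorname{vol}A/(L+3)^d$. Let $\mu$ be the probability measure on $[0,\infty)$ obtained by placing mass $p_\xi$ at $|\xi|$. Put
$$\varphi(s)=\int\cos(ts)\,d\mu(t).$$
The function $\varphi$ is continuous and even, and $|\varphi|\le1$.

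One coordinate of a uniform random unit vector has density $a_d(1-s^2)^m$ on $[-1,1]$. Since $1-|s|\le1-s^2\le1$ there, the normalizing constant satisfies $1/2\le a_d\le n/4$. Averaging the Fourier series over a sphere gives
$$r^{d-2}F(r)=a_d\int_{-r}^r\varphi(s)(r^2-s^2)^m\,ds\qquad(0<r\le2).\tag{4}$$

The distance set of $A$ is compact and omits 1, so $F$ vanishes in a neighbourhood of 1. Differentiate (4) up to $m$ times with respect to $r^2$, and set $r=1$. This gives $\int_{-1}^1\varphi(s)(1-s^2)^j\,ds=0$ for $0\le j\le m$. Since $\varphi$ is even, we conclude that
$$\int_{-1}^1\varphi(s)Q(s)\,ds=0\quad\text{for every polynomial $Q$ of degree less than }n.\tag{5}$$

For integers $k\ge0$, put
$$I_k=\int_0^1F(r)r^{d-1+2k}\,dr,\qquad M_k=\int_{-1}^1\varphi(s)s^{n+2k}\,ds.$$
By (4) and Fubini's theorem,
$$I_k=\frac{a_d}2\int_{-1}^1\varphi(s)\int_{s^2}^1y^k(y-s^2)^m\,dy\,ds.$$
Write the inner integral as $\int_0^1-\int_0^{s^2}$. The first part is a polynomial in $s$ of degree $2m<n$, so it contributes nothing. The second part equals $(-1)^m\frac{k!\,m!}{(k+m+1)!}s^{n+2k}$. As $I_k\ge0$, we obtain
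$$I_k=\frac{a_d}{n}\binom{n/2+k}{k}^{-1}|M_k|.\tag{6}$$

**Lemma 3.** Let $A$ be a bounded avoiding set of positive measure.

(a) For $0<\theta\le1/2$, we have $D_A([\sqrt{1-\theta},\sqrt{1+\theta}])\le d^2\omega_d\theta^m$.

(b) For large $d$, we have $D_A([0,1.1])\le3d\Delta$.

(c) Fix $0<\eta\le1/100$ and put $r_\eta=(1+\eta)/\sqrt2$. There is $c=c(\eta)>0$ such that $D_A([r_\eta,1.1])\le\Delta e^{-cd}$ for large $d$.

*Proof.* By translation and inner regularity, we may assume that $A$ is a compact subset of some $[0,L]^d$.

By (4) and (5),
$$r^{d-2}F(r)=2a_d\int_1^r\varphi(s)(r^2-s^2)^m\,ds.$$
If $|r^2-1|\le\theta$, this gives $r^{d-1}F(r)\le2a_d\,r|r-1|\,\theta^m\le d\,\theta^m$. Integrating in (3) over an interval of length less than 1 proves (a). In particular, $\theta=0.21$ gives
$$D_A([1,1.1])\le8d^2(0.84)^m\Delta.\tag{7}$$

Next, expand in Chebyshev polynomials:
$$s^j=2^{-j}\sum_{i=0}^j\binom ji T_{|j-2i|}(s).$$
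Take $j=n+2k$ and integrate against $\varphi$. By (5), only the terms with $i\le k$ or $i\ge n+k$ contribute. Chebyshev polynomials are bounded by 1 on $[-1,1]$, so
$$|M_k|\le4(k+1)2^{-n-2k}\binom{n+2k}{k}.$$
Also,
$$\binom{n+2k}{k}\Big/\binom{n/2+k}{k}=\prod_{i=1}^k\frac{n+k+i}{n/2+i}\le\big(2(1+k/n)\big)^k.$$
With (6) and $a_d\le n/4$, these estimates give
$$d\,\omega_dI_k\le2d(k+1)\Delta\Big(\frac{1+k/n}{2}\Big)^k.\tag{8}$$

For $k=0$, this says $D_A([0,1])\le2d\Delta$. For $k=\lfloor\eta n\rfloor$, it gives
$$D_A([r_\eta,1])\le r_\eta^{-2k}\,d\,\omega_dI_k\le2d(k+1)(1+\eta)^{-k}\Delta.$$
Adding (7) to these two bounds proves (b) and (c). ∎

Call $A$ *regular* if $\operatorname{vol}(A\cap B(u,1.1))\le6d\Delta$ for every $u\in A$. By (b) and Markov's inequality, for large $d$ every bounded avoiding set has a regular subset of at least half its volume.

## 4. Dense sets nearly attain the isodiametric bound

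**Proposition 4.** For every $\gamma>0$ there is $\varepsilon>0$ such that, for large $d$, every $\varepsilon$-dense avoiding set $A$ satisfies $D_A([0,1])\ge\Delta e^{-\gamma d}$.

*Proof.* Let $A\subseteq[0,L]^d$ be avoiding, with $L\ge d$ and $D_A([0,1])<\Delta e^{-\gamma d}$. We shall find $\tau=\tau(\gamma)>0$ such that
$$\operatorname{vol}A\le2^{-d}e^{-\tau d/2+O(\sqrt d)}L^d,\tag{9}$$
with an absolute implied constant. The proposition then follows with $\varepsilon=\tau/4$. By inner regularity it suffices to prove (9) for compact $A$, so we use the notation of Section 3.

**Step 1: an entire function that is small near 0.** Define
$$\psi(t)=\int_{-1}^1\varphi(s)\cos(ts)\,ds.$$
This function is even and entire, and $|\psi(t)|\le2e^{|\operatorname{Im}t|}$. By (5),
$$\psi(t)=\sum_{k\ge0}(-1)^{n/2+k}\frac{M_k\,t^{n+2k}}{(n+2k)!}.$$
Our hypothesis, together with (3), (6) and $a_d\ge1/2$, gives $|M_0|\le2^{-n}e^{-\gamma n}$. Since $F\ge0$, we have $I_k\le I_0$. Hence (6) gives $|M_k|\le\binom{n/2+k}{k}|M_0|$. Moreover,
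$$\binom{n/2+k}{k}\frac{n!}{(n+2k)!}=\frac1{k!}\prod_{j=1}^k\frac1{2(n+2j-1)}\le\frac1{k!\,(2n)^k}.$$
Summing the series and using $n!\ge(n/e)^n$, we get
$$|\psi(nz)|\le e^{-\gamma n}\,(e|z|/2)^n\,e^{n|z|^2/2}\qquad(z\in\mathbb C).\tag{10}$$

**Step 2: extending the saving to a fixed interval.** For $|w|<1$, put
$$z=\frac{2w}{1+w^2},\qquad q=\frac{1-w^2}{1+w^2},\qquad g(w)=\frac{\psi(nz)\,e^{-nq}}{2w^n}.$$
The function $g$ is holomorphic in the unit disc, because $\psi$ vanishes to order at least $n$ at 0. Both numbers $q\pm iz=(1\pm iw)/(1\mp iw)$ have positive real part, so $\operatorname{Re}q\ge|\operatorname{Im}z|$. Thus $|g(w)|\le|w|^{-n}$, and the maximum principle gives $|g|\le1$.

By (10),
$$|g(w)|\le e^{-\gamma n}\left(\frac{e^{1-\operatorname{Re}q+|z|^2/2}}{|1+w^2|}\right)^n.$$
The bracket is independent of $n$ and tends to 1 as $w\to0$. So there is $\rho=\rho(\gamma)\in(0,1/2)$ such that $|g|\le e^{-\gamma n/2}$ on $|w|=\rho$. Hadamard's three-circles theorem now gives
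$$|g(w)|\le e^{-\beta n}\quad\text{for }|w|\le\tfrac12,\qquad\text{where }\beta=\frac{\gamma\log2}{2\log(1/\rho)}.$$

For real $x\ne0$, define
$$H(x)=\int_1^\infty\sqrt{(y^{-2}-x^2)_+}\,dy.$$
If $|x|\ge1$, then $H(x)=0$. If $z=x\in(0,1)$, then $q=\sqrt{1-x^2}$ and $w=x/(1+q)$, and direct integration gives $H(x)=-q-\log w$. Also, $x\le4/5$ corresponds to $w\le1/2$. Therefore
$$|\psi(nx)|\le\begin{cases}2e^{-nH(x)-\beta n},&0<|x|\le4/5,\\[2pt] 2e^{-nH(x)},&|x|>4/5.\end{cases}\tag{11}$$

**Step 3: a test function.** Put $\tau=\min(1/10,\beta^2/2)$ and $J=2\lceil\sqrt n\rceil$. Define
$$v_j=\begin{cases}(1+j/J)^{-1},&1\le j<J/2,\\ (1+j/J)^{-1}+\tau,&J/2\le j\le J-1,\end{cases}$$
and
$$K(t)=\left(\frac{\sin(t/2J)}{t/2J}\right)^2\ \prod_{j=1}^{J-1}\cos^2\!\left(\frac{\sqrt{t^2-n^2v_j^2}}{2J}\right).$$
Each of the $J$ factors is an even entire function of exponential type $1/J$ and is nonnegative on $\mathbb R$. At a real point $t=nx$, the product of the cosine factors is at most
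$$\exp\Big(\frac nJ\sum_{j}\sqrt{(v_j^2-x^2)_+}\Big).$$

Without the added terms $\tau$, the exponent would be at most $nH(x)$, because the integrand defining $H$ is nonincreasing. Adding $\tau$ increases each square root by at most $\sqrt{2\tau}\le\beta$. It changes nothing when $|x|>4/5$, since every modified $v_j$ is at most $2/3+\tau<4/5$. By (11), it follows that
$$K(t)\,|\psi(t)|\le2\left(\frac{\sin(t/2J)}{t/2J}\right)^2\qquad(t\in\mathbb R).\tag{12}$$

The function $K$ is bounded and integrable on $\mathbb R$, and has exponential type at most 1. By the Paley–Wiener theorem,
$$K(t)=\int_{-1}^1h(s)\cos(ts)\,ds,\qquad h(s)=\frac1{2\pi}\int_{\mathbb R}K(t)\cos(ts)\,dt.$$
Using $K\ge0$, Fubini's theorem and (12), we obtain
$$\frac{\operatorname{vol}A}{(L+3)^d}K(0)\le\int K\,d\mu=\int_{-1}^1h\varphi=\frac1{2\pi}\int_{\mathbb R}K\psi\le2J.$$
Finally,
$$K(0)=\prod_j\cosh^2\Big(\frac{nv_j}{2J}\Big)\ge4^{-J}\exp\Big(\frac nJ\sum_jv_j\Big)\ge4^{-J}\exp\Big(n\Big(\log2-\frac1J+\frac\tau2\Big)\Big).$$
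Since $(L+3)^d\le e^3L^d$, this proves (9). ∎

Taking $\beta=\tau=0$ requires no hypothesis on $D_A$ and recovers Davies's bound.

## 5. Finding a large portion of a ball

**Proposition 5.** For every $0<\eta\le1/100$ there is $\varepsilon>0$ such that, for large $d$, every $\varepsilon$-dense avoiding set $A$ satisfies
$$\operatorname{vol}\big(A\cap B(x,\tfrac12+\eta)\big)\ge\Delta e^{-\eta d}\quad\text{for some }x\in\mathbb R^d.$$

*Proof.* Take $c=c(\eta)$ from Lemma 3(c), and put $\gamma=\min(\eta/2,c/3)$. Let $\varepsilon$ be half the constant that Proposition 4 gives for $\gamma$. Replace $A$ by a regular subset of at least half its volume. This subset is $2\varepsilon$-dense for large $d$, so Proposition 4 and Lemma 3(c) give
$$D_A([0,r_\eta])\ge\Delta e^{-\gamma d}-\Delta e^{-cd}\ge\tfrac12\Delta e^{-\gamma d}.$$

Call a pair of points *bad* if its distance lies in $(r_\eta,1.1]$. For $v\in A$, let $U_v=A\cap B(v,r_\eta)$, and let $b(v)$ be the $2d$-dimensional measure of the set of bad pairs in $U_v^2$. For $v$ uniform in $A$,
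$$\mathbb E\,(\operatorname{vol}U_v)^2\ge\tfrac14\Delta^2e^{-2\gamma d},\qquad \mathbb E\,b(v)\le6d\Delta\cdot\Delta e^{-cd}.$$
The first inequality is Cauchy–Schwarz. The second follows from Lemma 3(c) and regularity: a given pair lies in $U_v^2$ only for a set of $v$ of volume at most $6d\Delta$.

Since $c>2\gamma$, for large $d$ some $v$ satisfies
$$(\operatorname{vol}U_v)^2-d\,b(v)\ge\tfrac19\Delta^2e^{-2\gamma d}.$$
Put $U=U_v$. Then $\operatorname{vol}U\ge\Delta e^{-\gamma d}/3$, and two independent uniform points of $U$ form a bad pair with probability at most $1/d$.

Fix $k=k(\eta)\ge2$ such that
$$\sqrt{\frac{k}{k-1}}\cdot\frac{1+\eta}2\le\frac12+\eta,$$
and let $R$ be the Ramsey number $R(k,11)$. Sample $u_1,\dots,u_R$ independently and uniformly from $U$. For large $d$, with probability at least $1/2$ no pair is bad.

Suppose this happens. Every distance is then at most $r_\eta$ or greater than $1.1$. Since $\sqrt{2.2}\,r_\eta<1.1$, fact (R) rules out 11 points with all mutual distances greater than $1.1$. By Ramsey's theorem, some $k$ points have all mutual distances at most $r_\eta$.

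By (2), one of these $k$ points is within $r_\eta\sqrt{(k-1)/(2k)}$ of their centroid. Its distance from the centroid of the other $k-1$ points is $k/(k-1)$ times as large, and hence at most $\frac12+\eta$.

By symmetry and a union bound over ordered $k$-tuples,
$$\Pr\left(\Big|u_1-\frac{u_2+\dots+u_k}{k-1}\Big|\le\frac12+\eta\right)\ge\frac1{2R^k}.$$
Fixing suitable $u_2,\dots,u_k$ gives a ball of radius $\frac12+\eta$ that meets $U$ in volume at least $\Delta e^{-\gamma d}/(6R^k)$. For large $d$, this is at least $\Delta e^{-\eta d}$. ∎

## 6. The packing loss

Let $Z,Z'$ be independent centred Gaussian vectors in $\mathbb R^d$, each with independent coordinates of variance $1/d$. Fix $\theta=10^{-4}$. We have
$$|b+sZ|^2-|b|^2-s^2=2s\,b\cdot Z+s^2(|Z|^2-1).$$
The standard Gaussian and chi-square tail bounds therefore give an absolute constant $c_0>0$ such that, for large $d$,
$$\Pr\Big(\big||b+sZ|^2-|b|^2-s^2\big|>\theta/2\Big)\le e^{-c_0d}\qquad(|b|\le2,\ 0\le s\le1).\tag{13}$$
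From now on, fix
$$\eta=\min(1/200,\ c_0/11).$$

### Pieces, cores and halos

A *piece with centre $x$* is a measurable set $P\subseteq B(x,\frac12+\eta)$ of volume exactly $\Delta e^{-\eta d}$. Its normalization
$$S=2(P-x)\subseteq B(0,1+2\eta)$$
has volume $\omega_de^{-\eta d}$. By (1), for large $d$ the density of $Z$ is at least $e^{-3\eta d}/\omega_d$ throughout $B(0,1+2\eta)$. Hence
$$\frac{\operatorname{vol}E}{\operatorname{vol}S}\le e^{4\eta d}\Pr(Z\in E)\qquad\text{for measurable }E\subseteq S.\tag{14}$$

Let $\Lambda$ be the set of integer multiples of $10^{-5}$ in $[0,0.9]$. Define the *core* $G$ and the *halo* $C$ of the piece by
$$G=\Big\{z\in S:\ \Pr\big(\lambda z+\sqrt{1-\lambda^2}\,Z\in S\big)\ge e^{-5\eta d}\ \text{ for all }\lambda\in\Lambda\Big\},$$
$$C=x+1.05\,G.$$

**Lemma 6.** For large $d$, every piece satisfies $\operatorname{vol}C\ge\frac12(2.1)^d\operatorname{vol}P$.

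*Proof.* Fix $\lambda\in\Lambda$, and let $E$ be the set of $z\in S$ that fail the condition for this $\lambda$. Put $Z_\lambda=\lambda Z+\sqrt{1-\lambda^2}Z'$. The pair $(Z,Z_\lambda)$ has the same law as
$$\big(\sqrt\lambda\,W+\sqrt{1-\lambda}\,W',\ \sqrt\lambda\,W+\sqrt{1-\lambda}\,W''\big),$$
where $W,W',W''$ are independent copies of $Z$. Conditioning on $W$ and applying Cauchy–Schwarz gives the first inequality in
$$\Pr(Z\in E)^2\le\Pr(Z\in E,\ Z_\lambda\in E)\le e^{-5\eta d}\Pr(Z\in E).$$
The second follows from the definition of $E$ and the inclusion $E\subseteq S$.

Thus $\Pr(Z\in E)\le e^{-5\eta d}$, and (14) gives $\operatorname{vol}E\le e^{-\eta d}\operatorname{vol}S$. Since $\Lambda$ is a fixed finite set, $\operatorname{vol}G\ge\frac12\operatorname{vol}S=2^{d-1}\operatorname{vol}P$ for large $d$. ∎

The next lemma replaces the missing block structure.

**Lemma 7.** For large $d$, the following holds. Let $P,P'$ be pieces with centres $x,x'$ and cores $G,G'$. Suppose that $P\cup P'$ is avoiding and $|x-x'|>0.8$. If
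$$x+1.05z=x'+1.05z'\quad\text{with }z\in G,\ z'\in G',$$
then $|z-z'|>1.5$.

*Proof.* Suppose that $\ell=|z-z'|\le1.5$. Define
$$p(\lambda)=(1.05-\lambda/2)^2\ell^2+\frac{1-\lambda^2}{2}.$$
Then
$$p(0)=|x-x'|^2+\tfrac12>1,\qquad p(0.9)\le0.36\cdot2.25+0.095<1.$$
Since $|p'|<4$ on $[0,0.9]$, some $\lambda\in\Lambda$ satisfies $|p(\lambda)-1|\le\theta/2$. For this $\lambda$, consider the independent random points
$$u=x+\tfrac12\big(\lambda z+\sqrt{1-\lambda^2}\,Z\big),\qquad u'=x'+\tfrac12\big(\lambda z'+\sqrt{1-\lambda^2}\,Z'\big).$$
Let $\mathcal E$ be the event that $u\in P$, $u'\in P'$ and $\big||u-u'|^2-1\big|\le\theta$. We bound its probability in two ways.

By the definition of the cores, $\Pr(u\in P,\ u'\in P')\ge e^{-10\eta d}$. The difference $u-u'$ has the law of $b+sZ$, where
$$b=-(1.05-\lambda/2)(z-z'),\qquad s^2=(1-\lambda^2)/2.$$
Here $|b|\le2$ and $|b|^2+s^2=p(\lambda)$. So (13) gives
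$$\Pr(\mathcal E)\ge e^{-10\eta d}-e^{-c_0d}\ge\tfrac12e^{-10\eta d}\ge\tfrac12e^{-d/20}.$$

On the other hand, $1-\lambda^2\ge0.19$. By (1), each of $u,u'$ has density at most
$$\Big(\frac{2d}{0.19\,\pi}\Big)^{d/2}\le\frac{(e/0.19)^{d/2}}{\Delta}\le\frac{4^d}{\Delta}.$$
Apply Lemma 3(a) to the avoiding set $P\cup P'$, whose volume is at most $2\Delta$. This gives
$$\Pr(\mathcal E)\le\frac{16^d}{\Delta^2}\cdot2\Delta\cdot d^2\omega_d\theta^m=2\cdot10^6\,d^2\,(0.32)^d.$$
The two bounds are incompatible for large $d$. ∎

**Lemma 8.** For large $d$, the following holds. If $P_1,\dots,P_N$ are disjoint pieces contained in a regular avoiding set $A$, then every point of $\mathbb R^d$ lies in at most $120\,d\,e^{\eta d}$ of their halos.

*Proof.* Let $x_i$, $G_i$ and $C_i$ be the centres, cores and halos. Call indices $i,j$ *near* if $|x_i-x_j|\le0.8$.

Suppose that $i,j$ are near, and let $u,u'$ be independent and uniform in $P_i,P_j$. Apply (14) to both pieces, and then use (13) with $|x_i-x_j|^2+\frac12\le1.14$. We get
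$$\Pr(|u-u'|>1.1)\le e^{8\eta d}\Pr\big(|x_i-x_j+Z/\sqrt2|^2>1.21\big)\le e^{(8\eta-c_0)d}\le\tfrac12.$$
Fix $i$ and sum over all $j$ near $i$. Disjointness and regularity give
$$\tfrac12\Delta e^{-\eta d}\cdot\#\{j:j\text{ is near }i\}\le\mathbb E\,\operatorname{vol}(A\cap B(u,1.1))\le6d\Delta.$$
So each index is near at most $12de^{\eta d}$ indices, including itself.

Now fix $y\in\mathbb R^d$. Among the indices with $y\in C_i$, choose a maximal set of which no two are near. For the chosen indices, the points
$$z_i=(y-x_i)/1.05\in G_i\subseteq B(0,1.01)$$
have mutual distances greater than $1.5$, by Lemma 7. Since $1.01\sqrt{2.2}<1.5$, fact (R) shows that at most 10 indices were chosen. By maximality, every index with $y\in C_i$ is near one of them. ∎

### Proof of Theorem 1

Let $\varepsilon_1$ be the constant that Proposition 5 gives for our $\eta$. Decreasing it if necessary, assume $\varepsilon_1\le\eta$. Put $\varepsilon=\varepsilon_1/2$.

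Suppose that $d$ is large and odd, and that $A_0\subseteq[0,L]^d$ is avoiding, with $L\ge d$ and $\operatorname{vol}A_0\ge2^{-d}e^{-\varepsilon d}L^d$. Choose a regular subset $A\subseteq A_0$ with $\operatorname{vol}A\ge\frac12\operatorname{vol}A_0$.

Every measurable subset of $A$ of volume at least $\frac14\operatorname{vol}A_0$ is $\varepsilon_1$-dense. By Proposition 5, it therefore contains a piece. Remove pieces from $A$ one at a time until the remaining volume is less than $\frac14\operatorname{vol}A_0$. All pieces have the same positive volume, so the process stops. It yields disjoint pieces $P_1,\dots,P_N\subseteq A$ with
$$\sum_i\operatorname{vol}P_i\ge\tfrac14\operatorname{vol}A_0.$$

Their halos $C_i$ lie in $[-2,L+2]^d$. Lemmas 6 and 8 give
$$\tfrac18(2.1)^d\operatorname{vol}A_0\le\sum_i\operatorname{vol}C_i\le120\,d\,e^{\eta d}(L+4)^d.$$
Since $(L+4)^d\le e^4L^d$, it follows that
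$$(1.05)^d\le960\,e^4\,d\,e^{(\eta+\varepsilon)d}.$$
This is false for large $d$, because $\eta+\varepsilon<0.01<\log1.05$.

Hence, for large odd $d$, every avoiding set occupies less than a fraction $(2e^\varepsilon)^{-d}$ of every axis-parallel cube of side at least $d$. For large even $d$, apply this to the $(d-1)$-dimensional slices and use Fubini's theorem. In both cases,
$$m_1(\mathbb R^d)\le(2e^\varepsilon)^{-(d-1)}.$$
Since $2e^\varepsilon>2+\varepsilon$, the right-hand side is at most $(2+\varepsilon)^{-d}$ for large $d$. Theorem 1 follows with $\varepsilon_0=\varepsilon$. ∎
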